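\documentclass[11pt,leqno,oneside]{amsart}
\usepackage[width=6.5in,height=8.8in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{Geodesic Flows of Random Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth complex plane curve has points of positive curvature for the metric induced by the Fubini-Study one. We prove that the geodesic flow of a random curve of large degree $d$ is nevertheless Anosov, except with probability $\exp\big(-(\sqrt2/3+o(1))\sqrt d\,\ln(d)^{3/2}\big)$. The probability of having conjugate points obeys the same asymptotic law. On any polarized K\"ahler surface, we prove that random curves have Anosov geodesic flows with probability tending to one, with all positive Lyapunov exponents at least $\sqrt d/\ln(d)$.
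\end{abstract}

\maketitle

\section{Introduction}

A smooth complex curve $V$ in a K\"ahler manifold is a minimal surface, and inherits a Riemannian metric from the ambient space. When the latter is $\CP^2$, with its Fubini-Study metric of holomorphic sectional curvature $4$, the Gaussian curvature of $V$ equals
\[ K=4-2k^2, \]
where $k=|\mathrm{II}(e,e)|$ is the length of the second fundamental form on any unit tangent vector $e$. By the Gauss-Bonnet formula, the mean value of $K$ on a curve of degree $d$ is $2(3-d)$. However, $K=4$ at the inflection points, which exist as soon as $d\geq3$. Hence no plane curve is negatively curved, compare \cite{Nes}.

This obstruction disappears in higher codimension. Mohsen \cite{Moh} constructed negatively curved complex curves in projective manifolds of dimension at least three, and Ancona and Gayet \cite{AG2} studied the probabilistic counterpart of his results. In the plane, they asked how curved a random curve is \cite{AG1}, and proved that with probability bounded from below, the curvature is less than a negative multiple of $d$ on a definite proportion of the area.

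Such estimates leave open whether a typical plane curve has the global properties of a negatively curved surface. Is it free of conjugate points? Is its geodesic flow ergodic, or even Anosov? The first and last properties require control along every geodesic. Anosov metrics with some positive curvature do exist \cite{Ebe}, even on surfaces embedded in $\mathbb R^3$ \cite{DP}, and \cite{Kou} gives examples arising from linkages, but these surfaces are built for the purpose. To our knowledge, no complex plane curve was known to have an Anosov geodesic flow.

We answer these questions and compute how rare the exceptions are. Let
\begin{equation}\label{kostlan}
P=\sum_{\alpha_0+\alpha_1+\alpha_2=d}a_\alpha\sqrt{\frac{d!}{\alpha_0!\alpha_1!\alpha_2!}}\,Z_0^{\alpha_0}Z_1^{\alpha_1}Z_2^{\alpha_2}
\end{equation}
be a Kostlan polynomial, the $a_\alpha$ being independent standard complex Gaussian variables. Its zero locus $V_P\subset\CP^2$ is almost surely smooth.

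\begin{thm}\label{main}
The geodesic flow of a random complex plane curve of degree $d$ is Anosov with probability tending to one. More precisely,
\[
\lim_{d\to+\infty}\frac{\ln\PP(\text{the geodesic flow of $V_P$ is not Anosov})}{\sqrt d\,\ln(d)^{3/2}}=-\frac{\sqrt2}{3},
\]
and the same limit holds for the probability that $V_P$ has conjugate points.
\end{thm}

In particular, the geodesic flow of a typical plane curve is ergodic for the Liouville measure, by Anosov's theorem \cite{Ano}, and each of its exponential maps is a covering.

The constant has the following origin. Conjugate points on a complex line are at distance $\pi/2$. We prove that a curve whose flow is not Anosov contains embedded arcs of length arbitrarily close to $\pi/2$, whose bending energy $\int k^2$ is bounded independently of $d$, see Corollary \ref{arc} and Proposition \ref{embedded}. At the scale $1/\sqrt d$ of the random polynomial, such an arc is very long and almost straight. This forces $|P|$ to be at most $d^{-1/2+o(1)}$ on a large number of short segments, and the corresponding events are almost independent. Conversely, when $P$ is slightly smaller than this along a geodesic of $\CP^2$ of length slightly more than $\pi/2$, a barrier argument in the spirit of \cite{NS,GW} makes $V_P$ follow a complex line closely enough to inherit its conjugate points.

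Leaving the constant aside, the phenomenon holds on every projective surface, and the hyperbolicity is strong. Let $X$ be a connected compact complex surface with any K\"ahler metric, and $L\to X$ be a Hermitian holomorphic line bundle of positive curvature. We equip $H^0(X,L^d)$ with the Gaussian measure of its $L^2$ product.

\begin{thm}\label{general}
There exists $d_0$ such that for every $d\geq d_0$ and every $T\in[\ln(d),\sqrt d]$, the following holds with probability at least $1-e^{-T}$. The zero locus of a random section of $L^d$ has an Anosov geodesic flow, and the positive Lyapunov exponent of every ergodic invariant probability measure is at least $\sqrt d/T$.
\end{thm}

For $T=\ln(d)$, this bound on the exponents is optimal up to the logarithm, see Remark \ref{optimal}. We do not determine the exact rate of Theorem \ref{main} on a general surface.

Section \ref{prelim} collects the Gaussian estimates. Section \ref{deterministic} is deterministic and extracts an arc of small bending energy from a lack of hyperbolicity. Section \ref{upper} bounds the probability of such arcs, which yields Theorem \ref{general} and the upper estimate in Theorem \ref{main}. The matching lower estimate is the object of Section \ref{lower}.

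\section{Preliminaries}\label{prelim}

The letters $c,C$ denote positive constants which may change from line to line. They may depend on $X$, $L$ and on the auxiliary parameters $a,\delta$ fixed below, but never on $d$ or $T$.

\subsection{Random sections}

Let $s$ be a standard Gaussian vector of $H^0(X,L^d)$. Its zero locus is almost surely smooth for $d$ large enough, by Bertini's theorem. Its covariance is the Bergman kernel $B_d$, which satisfies, for $d$ large enough,
\begin{equation}\label{bergman}
B_d(x,x)\geq cd^2\qquad\text{and}\qquad |B_d(x,y)|\leq Cd^2e^{-c\sqrt d\dist(x,y)},
\end{equation}
see \cite{MM1,MM2}. We set $P=s/\nu_d$, where $\nu_d^2=\dim H^0(X,L^d)/Vol(X)$, so that $cd\leq\nu_d\leq Cd$. In the case of $\CP^2$ and $L=\mathcal O(1)$, this is the polynomial \eqref{kostlan}. We then view it as a function on the unit sphere $S^5\subset\mathbb C^3$, with covariance
\begin{equation}\label{cov}
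\EE\big(P(z)\overline{P(w)}\big)=\langle z,w\rangle^d,\qquad\text{where}\quad|\langle z,w\rangle|=\cos\dist([z],[w]).
\end{equation}
For every measurable $N\subset X$, we set $Q_N=\int_N|s|^2$.

\begin{lem}\label{lipschitz}
\begin{enumerate}
\item The pointwise Lipschitz constant of $|P|$ at $x\in X$ is at most $C\sqrt{d\,Q_{B(x,1/\sqrt d)}}$.
\item For every $t>0$, $\PP(Q_N\geq t)\leq\exp\big(Cd^2Vol(N)-t/2\big)$.
\end{enumerate}
\end{lem}

\pf (1) Choose holomorphic coordinates centered at $x$ and a holomorphic frame of $L$ of norm $e^{-\varphi}$, with $\varphi(z)=O(|z|^2)$ uniformly in $x$. Then $|s|=|p|e^{-d\varphi}$ with $p$ holomorphic. The weight has a critical point at $0$ and is bounded from below on $B(x,1/\sqrt d)$. The result follows from Cauchy's estimate $|\nabla p(0)|^2\leq Cd^3\int_{B(x,1/\sqrt d)}|p|^2$.

(2) The Hermitian form $Q_N$ has eigenvalues $\lambda_j\in[0,1]$, whose sum is $\int_NB_d(x,x)\leq Cd^2Vol(N)$. Thus $\EE(e^{Q_N/2})=\prod(1-\lambda_j/2)^{-1}\leq e^{\sum\lambda_j}$, and Markov's inequality applies. \epf

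\subsection{Small ball estimates}

If $(Y_1,\dots,Y_n)$ is a centered complex Gaussian vector with invertible covariance matrix $G$, then its density is at most $(\pi^n\det G)^{-1}$, so that
\begin{equation}\label{smallball}
\PP(\forall i,\ |Y_i|\leq\varepsilon)\leq\varepsilon^{2n}/\det G.
\end{equation}
In the other direction, \v Sid\'ak's inequality \cite{Sid} states that for every centered real Gaussian vector $(Y_1,\dots,Y_n)$ and all $\varepsilon_i>0$,
\begin{equation}\label{sidak}
\PP(\forall i,\ |Y_i|\leq\varepsilon_i)\geq\prod_i\PP(|Y_i|\leq\varepsilon_i).
\end{equation}
We also need an instance of Szeg\H o's lower bound for Toeplitz determinants.

\begin{lem}\label{toeplitz}
Let $0<h\leq1$ and $A=\big(e^{-h^2(i-j)^2/2}\big)_{0\leq i,j<m}$. Then the eigenvalues of $A$ are at least $e^{-\pi^2/(2h^2)}$, and $\det A\geq e^{-m\pi^2/(6h^2)}$.
\end{lem}

\pf By Poisson's summation formula, the symbol of $A$ satisfies
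\[
F(\theta)=\sum_{j\in\mathbb Z}e^{-h^2j^2/2}e^{ij\theta}=\frac{\sqrt{2\pi}}h\sum_{l\in\mathbb Z}e^{-(\theta+2\pi l)^2/(2h^2)}\geq e^{-\theta^2/(2h^2)}.
\]
If $v$ is a unit eigenvector with eigenvalue $\lambda$ and $\hat v(\theta)=\sum_jv_je^{ij\theta}$, then $\lambda=\frac1{2\pi}\int_{-\pi}^\pi F|\hat v|^2$, which gives the first claim. By Jensen's inequality, $\ln\lambda\geq\frac1{2\pi}\int_{-\pi}^\pi\ln(F)|\hat v|^2$. The second claim follows by summing over an orthonormal basis of eigenvectors, for which $\sum|\hat v|^2=m$. \epf

\section{Hyperbolicity and bending energy}\label{deterministic}

In this section, $V$ is a smooth compact complex curve of $X$. Its geodesics $\sigma$ are parameterized by arc length, and we write $K(t)$, $k(t)$ for the values of $K$, $k$ at $\sigma(t)$. The acceleration of $\sigma$ in $X$ has length $k(t)$. If $K_0\geq0$ bounds the holomorphic sectional curvature of $X$ from above, the Gauss equation gives
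\begin{equation}\label{gauss}
K\leq K_0-2k^2.
\end{equation}
Normal Jacobi fields along $\sigma$ are identified with solutions of $y''+Ky=0$.

\subsection{A criterion for the Anosov property}

We use the following classical theorem of Eberlein \cite{Ebe} and Klingenberg \cite{Kli}.

\begin{thm}\label{eberlein}
The geodesic flow of a closed Riemannian manifold is Anosov if and only if the manifold has no conjugate points and no nonzero normal Jacobi field is bounded on $\mathbb R$.
\end{thm}

\begin{defn}
Let $\omega>0$. The curve $V$ is $\omega$-coercive if for every geodesic of $V$ and every $y\in H^1(\mathbb R)$,
\[ \int(y'^2-Ky^2)\,dt\geq\omega^2\int y^2dt. \]
\end{defn}

\begin{lem}\label{coercive}
If $V$ is $\omega$-coercive, then its geodesic flow is Anosov and the positive Lyapunov exponent of every ergodic invariant probability measure is at least $\omega$.
\end{lem}

\pf A Jacobi field vanishing at both ends of an interval, extended by zero, satisfies $\int(y'^2-Ky^2)=0$. Hence there are no conjugate points. Next, if $y$ is a Jacobi field and $\phi$ is Lipschitz with compact support, integration by parts gives
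\begin{equation}\label{agmon}
\omega^2\int\phi^2y^2\leq\int\big((\phi y)'^2-K\phi^2y^2\big)=\int\phi'^2y^2.
\end{equation}
If $y$ is bounded, take $\phi(t)=\max(0,1-|t|/R)$. The right hand side is $O(1/R)$, so that $y=0$. The flow is thus Anosov by Theorem \ref{eberlein}.

Now let $y$ be a stable Jacobi field, so that $y$ and $y'$ decay exponentially at $+\infty$, and let $0<\alpha<\omega$. By approximation, \eqref{agmon} applies to the function $\phi$ which vanishes on $(-\infty,-1]$, equals $1+t$ on $[-1,0]$ and equals $\min(e^{\alpha t},R)$ on $[0,+\infty)$. Letting $R$ grow to $+\infty$, we get
\[ (\omega^2-\alpha^2)\int_0^{+\infty}e^{2\alpha t}y^2\leq\int_{-1}^0y^2. \]
Since $y''=-Ky$ with $K$ bounded, both $y$ and $y'$ are $O(e^{-\alpha t})$. The negative exponent is thus at most $-\omega$, and the positive one is its opposite. \epf

\subsection{Geodesics of small bending energy}

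\begin{pro}\label{energy}
Assume that $V$ is not $\omega$-coercive and set $\rho=\sqrt{K_0+\omega^2}$. Then $V$ has a geodesic along which, for both signs,
\[
\int_0^{\pi/(2\rho)}k(\pm u)^2\cos^2(\rho u)\,du\leq\frac\rho2\qquad\text{and}\qquad
\int_0^{\pi/(2\rho)}k(\pm u)^2\cos(\rho u)\,du\leq\frac\rho2\Big(1+\frac\pi2\Big).
\]
\end{pro}

\pf There exist a geodesic and a compact interval $J$ on which the first Dirichlet eigenvalue of $-\frac{d^2}{dt^2}-K$ is less than $\omega^2$. Let $y\geq0$ be the corresponding eigenfunction. We normalize it and translate time so that $y(0)=\max y=1$. By \eqref{gauss},
\[ q:=y''+\rho^2y\geq2k^2y\geq0\quad\text{on } J. \]
For all $x,t\in J$,
\begin{equation}\label{duhamel}
y(t)=y(x)\cos(\rho(t-x))+\frac{y'(x)}\rho\sin(\rho(t-x))+\frac1\rho\int_x^t\sin(\rho(t-u))q(u)\,du,
\end{equation}
and the last term is nonnegative when $|t-x|\leq\pi/\rho$. Choosing $x=0$, we deduce that $J$ contains $[-\pi/(2\rho),\pi/(2\rho)]$ and that $y(t)\geq\cos(\rho t)$ there. Choosing moreover $t=\pi/(2\rho)$, we get
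\[ 1\geq\frac2\rho\int_0^{\pi/(2\rho)}\cos(\rho u)k(u)^2y(u)\,du, \]
hence the first inequality.

We claim that $y'(x)\leq\rho$ for every $x$ in the interior of $J$. Indeed, if $y'(x)>0$, the sum of the first two terms of \eqref{duhamel} increases from $y(x)>0$ to $\sqrt{y(x)^2+y'(x)^2/\rho^2}$ in a time less than $\pi/(2\rho)$. The function $y$ stays above this sum, so it does not vanish in the meantime, and the claim follows from $y\leq1$. Therefore, for $0<t<\pi/(2\rho)$,
\[ 2\int_0^tk^2y\leq\int_0^tq=y'(t)+\rho^2\int_0^ty\leq\rho\Big(1+\frac\pi2\Big), \]
hence the second inequality. The other sign is obtained by reversing time. \epf

In the case of $\CP^2$, we lift geodesics horizontally through the Riemannian submersion $S^5\to\CP^2$. The acceleration in $S^5$ of such a lift $\gamma$ is $\gamma''+\gamma$, and has length $k$.

\begin{defn}\label{class}
Let $\mathcal C$ be the set of maps $\gamma:(-\pi/4,\pi/4)\to S^5$ of class $W^{2,2}_{loc}$ such that $|\gamma'|=1$, $\langle\gamma',\gamma\rangle=0$, and such that $k=|\gamma''+\gamma|$ satisfies, for both signs,
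\begin{equation}\label{bounds}
\int_0^{\pi/4}k(\pm u)^2\cos^2(2u)\,du\leq1\qquad\text{and}\qquad\int_0^{\pi/4}k(\pm u)^2\cos(2u)\,du\leq1+\frac\pi2\cdot
\end{equation}
\end{defn}

\begin{cor}\label{arc}
If the geodesic flow of a smooth plane curve $V_P$ is not Anosov, then $P\circ\gamma=0$ for some $\gamma\in\mathcal C$.
\end{cor}

\pf By Lemma \ref{coercive}, Proposition \ref{energy} applies for every $\omega>0$, with $K_0=4$. Let $\omega$ tend to $0$. The unit tangent bundle of $V_P$ being compact, a subsequence of the resulting geodesics converges. Any horizontal lift of the limit belongs to $\mathcal C$. \epf

\subsection{The arcs are embedded}

An arc passing several times through the same places would impose fewer conditions on $P$. In order to get the exact constant in Theorem \ref{main}, we have to exclude this.

\begin{pro}\label{embedded}
For every $0<a<\pi/4$, there exists $c_a>0$ such that for all $\gamma\in\mathcal C$ and all $s,t\in[-a,a]$,
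\[ \dist([\gamma(s)],[\gamma(t)])\geq c_a|s-t|. \]
\end{pro}

\pf Let us first prove that $t\mapsto[\gamma(t)]$ is injective. For $0\leq s\leq u\leq t<\pi/4$ with $s<t$,
\begin{equation}\label{ratio}
\frac{\sin(t-u)}{\sin(t-s)}=\cos(u-s)-\cot(t-s)\sin(u-s)\leq\frac{\sin(\pi/4-u)}{\sin(\pi/4-s)},
\end{equation}
while $\cos(2u)=2\sin(\pi/4-u)\cos(\pi/4-u)$.

Assume that $[\gamma(s)]=[\gamma(t)]$ with $0\leq s<t$. Let $W$ be the orthogonal projection of $\gamma$ onto the complex plane $\gamma(s)^\perp$. Then $W(s)=W(t)=0$, $|W'(s)|=1$ and $|W''+W|\leq k$, and integration by parts gives
\[ \int_s^t\sin(t-u)(W''+W)(u)\,du=-\sin(t-s)W'(s). \]
Set $b=\pi/4-s$. By \eqref{ratio}, the Cauchy-Schwarz inequality and the second bound in \eqref{bounds},
\[
1\leq\Big(1+\frac\pi2\Big)\int_0^b\frac{\tan v}{2\sin^2b}\,dv=\Big(1+\frac\pi2\Big)\frac{-\ln(1-\sin^2b)}{4\sin^2b}\leq\Big(1+\frac\pi2\Big)\frac{\ln2}2<0.9,
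\]
since $\sin^2b\leq1/2$. This is a contradiction, and the case $s<t\leq0$ is symmetric.

In order to treat the case $s<0<t$, set $\gamma_0(x)=\cos(x)\gamma(0)+\sin(x)\gamma'(0)$. By \eqref{ratio} and the first bound in \eqref{bounds},
\[
|\gamma(t)-\gamma_0(t)|^2\leq\Big(\int_0^t\sin(t-u)k(u)\,du\Big)^2\leq\sin^2(t)\int_0^{\pi/4}\frac{dv}{2\cos^2v}=\frac{\sin^2t}2\cdot
\]
Since $\sin\dist([z],[w])\leq|z-w|$ on $S^5$, we deduce that $\dist([\gamma(t)],[\gamma_0(t)])<t$. Likewise, $\dist([\gamma(s)],[\gamma_0(s)])<|s|$. But $\dist([\gamma_0(s)],[\gamma_0(t)])=t+|s|$, so that $[\gamma(s)]\neq[\gamma(t)]$.

Finally, $\mathcal C$ is bounded in $W^{2,2}$ on compact subintervals and the bounds \eqref{bounds} pass to weak limits, so that $\mathcal C$ is compact for the $C^1_{loc}$ topology. If no constant $c_a$ existed, we would get in the limit an element of $\mathcal C$ whose projection either is not injective or has a vanishing derivative. Both are impossible. \epf

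\section{Upper estimates}\label{upper}

In both proofs of this section, we replace an unknown arc with a family of short geodesic segments of $X$ taken from a finite list, and we sample $P$ along these segments. The covariance matrix of the samples is controlled through the off-diagonal decay of the Bergman kernel, as in \cite[Section 5]{KW} for separated points. In subsection \ref{sharp}, points of the same segment are strongly correlated, and Lemma \ref{toeplitz} accounts for this.

\subsection{Proof of Theorem \ref{general}}

Set $\omega=\sqrt d/T\geq1$. By Lemma \ref{coercive}, it suffices to bound the probability that $V_P$ is not $\omega$-coercive.

We first fix a constant $D$ such that the values of $P$ at any $D/(3\sqrt d)$-separated family of points, read in unit frames, have covariance matrix $G\geq c\,Id$. It exists by \eqref{bergman}. Indeed, the diagonal entries are bounded from below, whereas the moduli of the off-diagonal entries of a row sum to at most $C\sum_{l\geq1}l^4e^{-cDl}$, which tends to $0$ as $D$ grows. We set $b=24D/\sqrt d$.

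We then fix a maximal $1/(T\sqrt d)$-separated subset of $X$ and, at each of its points, a $1/T$-dense set of at most $CT^3$ unit tangent vectors. Let $\mathcal S$ be the set of geodesic segments of $X$ of length $b$ having these initial data. It has at most $Cd^6$ elements, and at most $CT^{11}$ of them start in a given ball of radius $T/\sqrt d$.

Assume that $V_P$ is not $\omega$-coercive. Since $\rho\leq C\omega$, Proposition \ref{energy} provides a geodesic $\sigma$ of $V_P$ with $\int_0^\ell k^2\leq C\omega$, where $\ell=c_0/\omega$ and $c_0>0$ is any small enough constant. In normal coordinates of $X$ centered at $\sigma(0)$, we have $|\sigma''|\leq C(k+1)$, so that $\sigma'$ varies by at most $C(\sqrt{c_0}+c_0)$ on $[0,\ell]$. We may thus fix $c_0<1/2$ such that
\[ \dist(\sigma(t),\sigma(t'))\geq|t-t'|/2\qquad\text{for all } t,t'\in[0,\ell]. \]
The interval $[0,\ell]$ contains $2n$ consecutive intervals of length $b$, where $n=\lfloor\ell/(2b)\rfloor\geq cT$. On $n$ of them, $\int k^2\leq C\omega/n$ and hence $\int k\leq C/T$. By Gronwall's lemma, the restriction of $\sigma$ to each of these $n$ intervals stays pointwise within $C/(T\sqrt d)$ of a segment of $\mathcal S$. On each of these segments, we mark the points with parameters $jD/\sqrt d$, $0\leq j<24$. For $d$ large enough, the $24n$ marked points are $D/(3\sqrt d)$-separated and lie within $C/(T\sqrt d)$ of $V_P$. There are at most $Cd^6(CT^{11})^n$ possibilities for this family of points.

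By Lemma \ref{lipschitz}, applied to $Cd^2$ balls of radius $2/\sqrt d$, the function $|P|$ is $T^{2/3}\sqrt d$-Lipschitz on $X$ except with probability $Cd^2e^{-cT^{4/3}}$. When it is, $|P|\leq CT^{-1/3}\leq T^{-1/4}$ at the marked points. For a given family, this has probability at most $(CT^{-1/2})^{24n}$ by \eqref{smallball}. Altogether,
\[
\PP(V_P\text{ is not $\omega$-coercive})\leq Cd^2e^{-cT^{4/3}}+Cd^6(C/T)^n.
\]
Since $n\geq cT$ and $T\geq\ln(d)$, this is at most $e^{-T}$ for $d$ large enough. \epf

\begin{rem}\label{optimal}
The logarithmic derivative $u$ of the unstable Jacobi fields satisfies $u'+u^2+K=0$. For the normalized Liouville measure, the mean of $u^2$ thus equals the mean of $-K$, which is $O(d)$ by the adjunction and Gauss-Bonnet formulas. The Lyapunov exponent of this measure is the mean of $u$, and is therefore $O(\sqrt d)$.
\end{rem}

\subsection{The upper estimate of Theorem \ref{main}}\label{sharp}

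\begin{pro}\label{upperbound}
Let $p_d$ be the probability that the geodesic flow of $V_P\subset\CP^2$ is not Anosov. Then,
\[ \limsup_{d\to+\infty}\frac{\ln p_d}{\sqrt d\,\ln(d)^{3/2}}\leq-\frac{\sqrt2}3\cdot \]
\end{pro}

\pf Fix $0<a<\pi/4$ and $0<\delta<1/10$, and set
\[
\beta=1-8\delta,\qquad b=d^{\delta-1/2},\qquad n=\Big\lfloor\frac{2a}{(1+\delta)b}\Big\rfloor.
\]
Fix a $1/d$-dense set of at most $d^C$ orthonormal pairs $(z,w)$ of $\mathbb C^3$. We call segment any of the curves $t\in[0,b]\mapsto\cos(t)z+\sin(t)w$ associated with these pairs, and measure distances between segments in $\CP^2$.

(i) \textit{Reduction to finitely many families of segments.} Assume that the flow is not Anosov and let $\gamma$ be given by Corollary \ref{arc}. By \eqref{bounds}, $\int_{-a}^ak^2\leq C$. The interval $[-a,a]$ contains $n$ intervals of length $b$ separated by gaps of length $\delta b$. On at least $(1-\delta)n$ of them, $\int k^2\leq C/(\delta n)\leq Cb$. If $[t_0,t_0+b]$ is such an interval and $t\in[0,b]$, then
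\[
|\gamma(t_0+t)-\cos(t)\gamma(t_0)-\sin(t)\gamma'(t_0)|\leq b\int_{t_0}^{t_0+b}k\leq Cb^2=Cd^{2\delta-1}.
\]
Call admissible a family of $\lceil(1-\delta)n\rceil$ segments at mutual distances at least $c_a\delta b/2$. By Proposition \ref{embedded}, for $d$ large enough there exists an admissible family such that
\begin{equation}\label{close}
\text{every point of each of its segments lies within $Cd^{2\delta-1}$ of $V_P$.}
\end{equation}
There are at most $d^{Cn}=e^{o(\sqrt d)}$ admissible families. We now fix one of them and bound the probability of \eqref{close}.

(ii) \textit{The polynomial is small on most segments.} The $2/\sqrt d$-neighborhoods $N_i$ of the segments are disjoint, and their union $N$ has volume at most $Cnbd^{-3/2}\leq Cd^{-3/2}$. By Lemma \ref{lipschitz},
\[ \PP(Q_N\geq d^{1/2+\delta})\leq\exp(-cd^{1/2+\delta}). \]
Outside this event, all but at most $\delta n$ segments satisfy $Q_{N_i}\leq d^{1/2+\delta}/(\delta n)\leq Cd^{2\delta}$. The pointwise Lipschitz constant of $|P|$ is at most $Cd^{1/2+\delta}$ within $1/\sqrt d$ of such a segment. Thus \eqref{close} implies that on some subfamily of $n'=\lceil(1-2\delta)n\rceil$ segments,
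\begin{equation}\label{small}
|P|\leq Cd^{3\delta-1/2}\leq d^{-\beta/2}.
\end{equation}
There are at most $2^n=e^{o(\sqrt d)}$ subfamilies, and we fix one of them.

(iii) \textit{The determinant.} Set $h=\pi/\sqrt{2\beta\ln(d)}$ and $m=\lfloor d^\delta/h\rfloor$. We sample $P$ at the parameters $jh/\sqrt d$, $0\leq j<m$, on each of the $n'$ segments, and denote by $G$ the covariance matrix of these $mn'$ values. By \eqref{cov}, the entries corresponding to two points of the same segment are
\[ \cos^d\big((i-j)h/\sqrt d\big)=e^{-h^2(i-j)^2/2}+O(1/d). \]
The other entries are at most $e^{-cd^{2\delta}}$ in modulus. Let $G_0$ be the block diagonal matrix made of $n'$ copies of the matrix $A$ of Lemma \ref{toeplitz}. Summing over rows, we get $\|G-G_0\|=O(d^{2\delta-1})$. On the other hand, Lemma \ref{toeplitz} gives
\[ G_0\geq d^{-\beta}Id=d^{8\delta-1}Id\qquad\text{and}\qquad\det G_0\geq d^{-\beta mn'/3}. \]
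Hence $G\geq G_0/2$ for $d$ large enough. By \eqref{smallball}, the probability of \eqref{small} is at most
\[ d^{-\beta mn'}/\det G\leq\big(2d^{-2\beta/3}\big)^{mn'}. \]

Combining the three steps, $p_d\leq e^{o(\sqrt d)}\big(\exp(-cd^{1/2+\delta})+(2d^{-2\beta/3})^{mn'}\big)$, where
\[ mn'=(1+o(1))\,\frac{1-2\delta}{1+\delta}\cdot\frac{2a}\pi\sqrt{2\beta d\ln(d)}. \]
The upper limit in the statement is thus at most
\[ -\frac{1-2\delta}{1+\delta}\cdot\frac{4a}\pi\cdot\frac{\sqrt2}3\,\beta^{3/2}. \]
We conclude by letting $\delta$ tend to $0$ and $a$ to $\pi/4$. \epf

\section{The lower estimate}\label{lower}

We work near the line $Z_2=0$, in the coordinates
\begin{equation}\label{coordinates}
Z=\Big(\frac{e^{-i\zeta}}{\sqrt2},\frac{e^{i\zeta}}{\sqrt2},u\Big),\qquad\zeta=\frac z{\sqrt d},\qquad u=\frac v{\sqrt d}\cdot
\end{equation}
The polynomial \eqref{kostlan} then reads $P=\sum_{l=0}^d\binom dl^{1/2}d^{-l/2}v^lf_l(z)$, where the functions
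\begin{equation}\label{fl}
f_l(z)=\sum_{j=0}^{d-l}a_{j,l}\sqrt{2^{l-d}\binom{d-l}j}\;e^{i(2j-d+l)z/\sqrt d}
\end{equation}
are independent, with $a_{j,l}=a_{(d-l-j,j,l)}$. We write
\[ P=f_0(z)+vH(z,v), \]
so that $f_0$ and $H$ are independent. Throughout this section, we fix $\pi/4<a<1$ and $0<\delta<1/10$, and set
\[ R=\{z\in\mathbb C\ |\ |\mathrm{Re}\,z|\leq a\sqrt d+2,\ |\mathrm{Im}\,z|\leq2\}. \]

\subsection{A sufficient condition for conjugate points}

\begin{pro}\label{conjugate}
For $d$ large enough, if $V_P$ is smooth, $|f_0|\leq d^{-1/2-\delta}$ on $R$ and $|H|\geq1$ on $R\times\{|v|\leq1\}$, then $V_P$ has conjugate points.
\end{pro}

\pf By Rouch\'e's theorem, for every $z\in R$ the function $f_0(z)+vH(z,v)$ has exactly one zero $v(z)$ in the unit disk. It depends holomorphically on $z$, and $|v(z)|\leq d^{-1/2-\delta}$. Thus $V_P$ contains the graph of $g(\zeta)=v(\sqrt d\,\zeta)/\sqrt d$. On the rectangle
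\[ R'=\{|\mathrm{Re}\,\zeta|\leq a+1/\sqrt d,\ |\mathrm{Im}\,\zeta|\leq1/\sqrt d\}, \]
Cauchy's estimates give $g^{(j)}=O(d^{j/2-1-\delta})$ for $0\leq j\leq4$.

Set $\eta=\mathrm{Im}\,\zeta$. By \eqref{coordinates}, the metric induced on this graph is $\lambda|d\zeta|^2$, with
\[
\lambda=\partial_\zeta\partial_{\bar\zeta}\ln\big(\cosh(2\eta)+|g|^2\big)=\frac1{\cosh^2(2\eta)}+\partial_\zeta\partial_{\bar\zeta}\Psi,\qquad\Psi=\ln\Big(1+\frac{|g|^2}{\cosh(2\eta)}\Big).
\]
The first term is the metric of the line. It has curvature $4$, and $t\mapsto\zeta=t$ is one of its unit speed geodesics. The derivatives of $\Psi$ of order $j\leq4$ are $O(d^{j/2-2-2\delta})$ on $R'$. Hence the two metrics and their Christoffel symbols differ by $O(d^{-1/2-2\delta})$, and $K=4+O(d^{-2\delta})$ on $R'$.

Consider the geodesic of $V_P$ issued from $\zeta=0$ in the real direction. By Gronwall's lemma, it satisfies $\zeta(t)=t+O(d^{-1/2-2\delta})$ as long as it stays in $R'$. It therefore stays in $R'$ for all $|t|\leq a$. Since $2a>\pi/2$, we have $K>(\pi/(2a))^2$ along this arc of length $2a$ for $d$ large enough. Sturm's comparison theorem provides two conjugate points. \epf

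\subsection{The barrier}

\begin{lem}\label{barrier}
The probability that $|H|\geq1$ on $R\times\{|v|\leq1\}$ is at least $\exp(-C\sqrt d\ln(d))$.
\end{lem}

\pf By \eqref{fl}, $\EE|f_l(z)|^2=\cosh^{d-l}(2\,\mathrm{Im}\,z/\sqrt d)\leq e^{2(\mathrm{Im}\,z)^2}$, while $\binom dld^{-l}\leq1/l!$. The variance of $H$ is thus bounded on $\{|\mathrm{Im}\,z|\leq3,\ |v|\leq2\}$.

Write $H=H_0+H_1$, where $H_0$ is the term of $f_1$ of index $j=\lfloor(d-1)/2\rfloor$. Then $H_0$ and $H_1$ are independent, and $\EE(e^{c|H_1|^2})\leq2$ on the above domain for some $c>0$. The function $e^{c|H_1|^2}$ being plurisubharmonic, the mean value inequality gives
\[ \EE\Big(\sup_{R\times\{|v|\leq1\}}e^{c|H_1|^2}\Big)\leq C\sqrt d. \]
Hence $|H_1|\leq C\sqrt{\ln(d)}$ on $R\times\{|v|\leq1\}$ with probability at least $1/2$. By Stirling's formula, $|H_0|\geq c|a_{j,1}|d^{-1/4}$ on $R$. It thus suffices to require in addition that $|a_{j,1}|\geq C'd^{1/4}\sqrt{\ln(d)}$ for a large constant $C'$, which has probability $\exp(-C'^2\sqrt d\ln(d))$. \epf

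\subsection{Small values along an arc}

Small deviations of smooth stationary Gaussian processes on a fixed interval are studied in \cite{AILZ}. We need the regime of a long interval, with the exact constant.

\begin{pro}\label{deviation}
For $d$ large enough,
\[
\ln\PP\Big(\sup_R|f_0|\leq d^{-1/2-\delta}\Big)\geq-\frac{16(a+\delta)(1+\delta)}{3\pi}\Big(\frac12+2\delta\Big)^{3/2}\sqrt d\,\ln(d)^{3/2}-C\sqrt d\ln(d).
\]
\end{pro}

\pf Write $f_0(z)=\sum_ja_jb_je^{i\omega_jz}$, where $a_j=a_{j,0}$, $b_j^2=2^{-d}\binom dj$ and $\omega_j=(2j-d)/\sqrt d$. By Hoeffding's inequality,
\begin{equation}\label{hoeffding}
\sum_{|\omega_j|\geq x}b_j^2\leq2e^{-x^2/2}\qquad\text{for all } x\geq0.
\end{equation}
Set $\Omega=\lceil5\sqrt{\ln(d)}\rceil$ and, for every integer $l$ with $|l|\leq\Omega$,
\[ \varphi_l(z)=\sum_{l-1/2\leq\omega_j<l+1/2}a_jb_je^{i(\omega_j-l)z}. \]
By \eqref{hoeffding}, the variance of $\varphi_l$ on the real axis is at most $v_l=2\exp(-(|l|-1)_+^2/2)$.

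Let $\tau=2\pi/(1+\delta)$. Choose an entire function $\psi$ whose Fourier transform is smooth, equals $\tau$ on $[-1/2,1/2]$ and is supported in $[-(1+\delta)/2,(1+\delta)/2]$. It decreases faster than any power in the strip $|\mathrm{Im}\,z|\leq2$. By Poisson's summation formula, $e^{i\omega z}=\sum_{r\in\mathbb Z}e^{i\omega r\tau}\psi(z-r\tau)$ whenever $|\omega|\leq1/2$, so that
\begin{equation}\label{sampling}
\varphi_l(z)=\sum_{r\in\mathbb Z}\varphi_l(r\tau)\psi(z-r\tau).
\end{equation}
Set $\varepsilon=d^{-1/2-2\delta}=e^{-\Lambda}$ and let $E$ be the event
\[
|a_j|\leq d\ \text{ for all } j,\qquad|\varphi_l(r\tau)|\leq\varepsilon\ \text{ for all } |l|\leq\Omega\text{ and }|r|\tau\leq(a+\delta)\sqrt d.
\]
On $E$, all the samples in \eqref{sampling} are bounded by $2d^2$. For $z\in R$, those with $|r|\tau>(a+\delta)\sqrt d$ thus contribute $O(d^{-2})$, and $|\varphi_l|\leq C\varepsilon$ on $R$. The frequencies which appear in no $\varphi_l$ satisfy $|\omega_j|\geq\Omega$, and $b_j\leq\sqrt2e^{-\omega_j^2/4}$ by \eqref{hoeffding}. Hence, on $E$ and for $d$ large enough,
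\[
\sup_R|f_0|\leq C\Omega e^{2\Omega}\varepsilon+Cd^2e^{-\Omega^2/4+2\Omega}\leq d^{-1/2-\delta}.
\]

It remains to bound $\PP(E)$ from below. We apply \eqref{sidak} to the real and imaginary parts of the variables defining $E$, with halved thresholds. The conditions on the $a_j$ contribute a factor at least $1/2$, and each sample of $\varphi_l$ a factor at least $c\min(1,\varepsilon^2/v_l)$. For a given $r$, minus the logarithm of the product of these factors over $l$ is at most
\[
\sum_{|l|\leq\Omega}\Big(C+\big(2\Lambda-(|l|-1)_+^2/2\big)_+\Big)\leq\int_{\mathbb R}(2\Lambda-x^2/2)_+dx+C\ln(d)=\frac{16}3\Lambda^{3/2}+C\ln(d).
\]
There are at most $(a+\delta)(1+\delta)\sqrt d/\pi+1$ values of $r$, and $\Lambda=(1/2+2\delta)\ln(d)$, which gives the stated bound. \epf

\subsection{Proof of Theorem \ref{main}}

Let $q_d$ be the probability that $V_P$ has conjugate points. Since $f_0$ and $H$ are independent, Proposition \ref{conjugate}, Lemma \ref{barrier} and Proposition \ref{deviation} give
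\[
\liminf_{d\to+\infty}\frac{\ln q_d}{\sqrt d\,\ln(d)^{3/2}}\geq-\frac{16(a+\delta)(1+\delta)}{3\pi}\Big(\frac12+2\delta\Big)^{3/2}.
\]
As $\delta$ tends to $0$ and $a$ to $\pi/4$, the right hand side tends to $-\frac43\,2^{-3/2}=-\sqrt2/3$. By Theorem \ref{eberlein}, $q_d\leq p_d$. Both limits of Theorem \ref{main} now follow from Proposition \ref{upperbound}. \epf

\end{document}
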